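\documentclass[reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Open problem}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Isotropic elliptic equations in a half-space]{The Berestycki--Caffarelli--Nirenberg conjecture for fully nonlinear equations: isotropy and one-dimensional symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an elliptic operator invariant under rotations and reflections. We study bounded nonnegative solutions of
\[
F(D^2u,\nabla u,u)=0\quad\text{in }\R^N_+,\qquad u=0\quad\text{on }\partial\R^N_+ .
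\]
For $\Delta u+f(u)=0$, the conjecture of Berestycki, Caffarelli and Nirenberg that such solutions are one-dimensional was proved recently by Qian, Wang and Wei and by Huang, Zhou and Zou. We prove its fully nonlinear counterpart in every dimension. If $F$ is of class $C^2$, every solution with finite $C^{2,\alpha}$ norm depends only on $x_N$. If $F$ is only Lipschitz and uniformly elliptic, with a quadratic condition on its gradient dependence, the same holds for viscosity solutions whenever $F(0,0,0)\ge0$ or $u$ is monotone. This covers the Pucci operators and all isotropic Isaacs operators with a sign-changing reaction. The quadratic condition cannot be dropped. Nonmonotone solutions of nonsmooth equations with $F(0,0,0)<0$ remain unclassified.

The main step is the estimate $|\nabla_{x'}u|\le Cx_N\partial_Nu$. Its proof applies the Harnack inequality to the derivative of $u$ along a suitable infinitesimal rigid motion, and needs neither an energy nor second derivatives of $u$.
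\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}

Let $N\ge2$, write $x=(x',x_N)$ and $\R^N_+=\{x_N>0\}$, and consider
\begin{equation}\label{eq_P}
\begin{cases}
F(D^2u,\nabla u,u)=0&\text{in }\R^N_+,\\
u\ge0&\text{in }\R^N_+,\\
u=0&\text{on }\partial\R^N_+ .
\end{cases}
\end{equation}
Unless we say otherwise, a solution is a viscosity solution that is continuous up to the boundary. We write $M:=\sup u$ and $u_N:=\partial_Nu$.

For the equation $\Delta u+f(u)=0$ with $f$ Lipschitz, Berestycki, Caffarelli and Nirenberg \cite{BCN1} showed that a bounded positive solution with $f(M)\le0$ depends only on $x_N$. They conjectured that $f(M)=0$ always holds \cite[p.~73]{BCN2}. The conjecture was confirmed in low dimensions or for special $f$ in \cite{BCN2,FV,CLZ,DF}, among others. It was settled in December 2026 by Qian, Wang and Wei \cite{QWW} and, independently, by Huang, Zhou and Zou \cite{HZZ}. Both papers concern the Laplacian.

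Much less is known for fully nonlinear operators, although \eqref{eq_P} arises for them in the same way, as a boundary blow-up limit. For Pucci's operators and $f(u)=u^p$, Quaas and Sirakov \cite{QS1} proved monotonicity. They deduced nonexistence of bounded positive solutions when $p$ does not exceed a Serrin-type exponent of $\R^{N-1}$; see also \cite{LZ}. Fuentes and Quaas \cite{FQ} obtained one-dimensional symmetry for Hamilton--Jacobi equations with Pucci diffusion. We know of no symmetry theorem for a general reaction, even for Pucci's operators.

Let $\cM^\pm$ be the Pucci operators with constants $0<\lambda\le\Lambda$. Thus $\cM^+(X)$ and $\cM^-(X)$ are the maximum and minimum of $\operatorname{tr}(AX)$ over $\lambda I\le A\le\Lambda I$. We use three hypotheses.
\begin{enumerate}[label=(F\arabic*)]
\item \emph{Isotropy.} $F(O^TXO,O^Tp,s)=F(X,p,s)$ for every $O\in O(N)$.
\item \emph{Uniform ellipticity.} For every $K>0$ there is $L\ge1$ such that, for $|s|,|r|\le K$,
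\[
\cM^-(X-Y)-L(|p-q|+|s-r|)\le F(X,p,s)-F(Y,q,r)\le\cM^+(X-Y)+L(|p-q|+|s-r|).
\]
\item \emph{Quadratic gradient dependence.} For every $K>0$ there is $L\ge1$ such that, for $|s|\le K$,
\[
|F(X,p,s)-F(X,q,s)|\le L(|p|+|q|)\,|p-q| .
\]
\end{enumerate}
Condition (F3) is empty if $F$ does not depend on $p$. It holds on bounded sets for every isotropic $F\in C^2$, since such an $F$ is even in $p$. No convexity is assumed, so solutions need not be of class $C^2$ \cite{NV}.

\subsection{Three steps and their obstructions}

\emph{Monotonicity.} If $F(0,0,0)\ge0$, moving planes give $u_N>0$, as in \cite{Da,QS1}. If $F(0,0,0)<0$, the planes may stop because translates of $u$ approach a periodic profile. For the Laplacian, Qian, Wang and Wei \cite{QWW} exclude this by comparing two growth rates. We adapt their scheme to smooth isotropic operators.

\emph{The limit at infinity.} A monotone solution converges, as $x_N\to\infty$, to a solution in $\R^{N-1}$. The heart of the problem is to show that this limit is constant. Arguments based on stability need a variational structure. The height-dependent sliding of \cite{QWW} needs a pointwise bound on second derivatives of the limit. Neither is available under (F1)--(F2). We use only the fact that the derivative of $u$ along any Killing field obeys the Harnack inequality on balls where it is nonnegative. At a near maximum of a weighted slope of $u$, one can choose a Killing field whose derivative is nonnegative nearby but too small at the center. The quadratic weight corresponds to the quadratic displacement in \cite{QWW}. Maximizing a weighted slope is also the idea of Korevaar's gradient estimate \cite{Ko}.

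\emph{Uniqueness of the profile.} Once the limit is constant, we trap $u$ between its horizontal supremum and a family of radial subsolutions, in the spirit of \cite{CS,BCN1}. Condition (F3) gives the one-dimensional equation a first integral, which replaces the energy.

\subsection{Main results}

The first theorem does not use (F3).

\begin{theorem}[Slope estimate]\label{thm_slope}
Assume {\rm(F1)--(F2)} and let $u\not\equiv0$ be a bounded solution of \eqref{eq_P}. Suppose that $F(0,0,0)\ge0$, or that $u$ is nondecreasing in $x_N$. Then $u_N>0$ in $\R^N_+$, and there is $C>0$ such that
\begin{equation}\label{eq_slope}
|\nabla_{x'}u|\le C\,x_N\,u_N\qquad\text{for }x_N\ge1 .
\end{equation}
Moreover $u\to M$ as $x_N\to\infty$, locally uniformly in $x'$, and $F(0,0,M)=0$.
\end{theorem}

\begin{theorem}[Symmetry for nonsmooth operators]\label{thm_sym}
In the setting of Theorem \ref{thm_slope}, assume also {\rm(F3)}. Then $u$ depends only on $x_N$, and it is uniquely determined by $M$.
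\end{theorem}

For Pucci's operators this gives a complete list of solutions.

\begin{corollary}\label{cor_pucci}
Let $f$ be locally Lipschitz with $f(0)\ge0$, let $M>0$, and put
\[
g_+:=\frac{f^+}{\lambda}-\frac{f^-}{\Lambda},\qquad g_-:=\frac{f^+}{\Lambda}-\frac{f^-}{\lambda}.
\]
Problem \eqref{eq_P} for $\cM^\pm(D^2u)+f(u)=0$ has a solution with supremum $M$ if and only if
\[
f(M)=0\qquad\text{and}\qquad\int_s^Mg_\pm(r)\,dr>0\quad\text{for every }s\in[0,M).
\]
This solution is unique and one-dimensional.
\end{corollary}

In particular, the restriction on the exponent in \cite{QS1} is unnecessary. For smooth operators, neither a sign condition nor monotonicity has to be assumed.

\begin{theorem}[Symmetry for smooth operators]\label{thm_smooth}
Let $F\in C^2$ satisfy {\rm(F1)}, with $F_X$ positive definite at every point. Let $u\not\equiv0$ be a solution of \eqref{eq_P} with $\|u\|_{C^{2,\alpha}(\overline{\R^N_+})}<\infty$ for some $\alpha\in(0,1)$. Then $u$ depends only on $x_N$. Either $u_N>0$ and $F(0,0,M)=0$, or $F(0,0,0)<0$ and $u$ is periodic. The second alternative does not occur if $u>0$.
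\end{theorem}

For example, Theorem \ref{thm_smooth} applies to
\[
\operatorname{div}\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}+f(u)=0,\qquad f\in C^2,
\]
whenever $u\in C^2(\overline{\R^N_+})$ and $u$, $\nabla u$ are bounded. The $C^{2,\alpha}$ bound then follows from \cite[Chapters 13 and 6]{GT}.

Theorem \ref{thm_sym} is false without (F3), already in the plane.

\begin{theorem}[A counterexample]\label{thm_counter}
For every $N\ge2$, problem \eqref{eq_P} for the equation
\begin{equation}\label{eq_counter}
\Delta u+3|\nabla u|+2(u-1)=0
\end{equation}
has a classical solution with $0<u<1$ and $u_N>0$ in $\R^N_+$ that is not a function of $x_N$ alone.
\end{theorem}

One case is not covered by these results.

\begin{problem}
Let $f$ be locally Lipschitz with $f(0)<0$. Is every bounded positive solution of \eqref{eq_P} for $\cM^\pm(D^2u)+f(u)=0$ nondecreasing in $x_N$?
\end{problem}

By Theorem \ref{thm_sym}, a positive answer would give symmetry. Our proof of Theorem \ref{thm_smooth} relies on linearization and unique continuation, which we do not have for $\cM^\pm$.

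\subsection{Organization}
Section \ref{sec_prelim} collects standard tools, and Section \ref{sec_planes} treats the moving planes. Theorem \ref{thm_slope} is proved in Section \ref{sec_slope}, and Theorem \ref{thm_sym} and Corollary \ref{cor_pucci} in Section \ref{sec_sym}. Sections \ref{sec_smooth} and \ref{sec_counter} contain the proofs of Theorems \ref{thm_smooth} and \ref{thm_counter}.

\section{Preliminaries}\label{sec_prelim}

In Sections \ref{sec_prelim} to \ref{sec_sym} we assume (F1)--(F2), and $u\not\equiv0$ is a bounded solution of \eqref{eq_P}. Truncating $F$ in $s$ outside $[-M,M]$, we may take $L$ independent of $K$. We put $\Sigma_t:=\{0<x_N<t\}$.

Let $\cS(\Omega)$ be the set of continuous functions that satisfy, in the viscosity sense in $\Omega$,
\begin{align}
\cM^-(D^2\phi)-L|\nabla\phi|-L|\phi|&\le0,\label{eq_super}\\
\cM^+(D^2\phi)+L|\nabla\phi|+L|\phi|&\ge0.\notag
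\end{align}
This set is closed under multiplication by constants and under locally uniform limits. We use the following known facts.

\begin{enumerate}[label=(P\arabic*)]
\item If $v_1$ is a supersolution and $v_2$ a subsolution of $F=0$, then $v_1-v_2$ satisfies \eqref{eq_super}. Hence the difference of two solutions lies in $\cS$. This follows from (F2) and the theorem on sums; see \cite[Theorem 3.2]{CIL} and \cite{DS}.
\item There is $C_H=C_H(N,\lambda,\Lambda,L)$ such that $\sup_{B_{r/2}}\phi\le C_H\inf_{B_{r/2}}\phi$ for $r\le1$ and every nonnegative $\phi\in\cS(B_r)$; see \cite{CC,QS2,KS}.
\item A nonnegative solution of \eqref{eq_super} in a domain is positive or identically zero. If it is positive, and it is $C^1$ up to a flat boundary point where it vanishes, then its inner normal derivative there is positive \cite{BD}.
\item There are $\beta\in(0,1)$ and $C$, depending only on $N,\lambda,\Lambda,L$, such that for every $y\in\overline{\R^N_+}$
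\[
\|u\|_{C^{1,\beta}(B_1(y)\cap\overline{\R^N_+})}\le C\Big(\sup_{B_2(y)\cap\R^N_+}u+|F(0,0,0)|\Big);
\]
see \cite{CC,SS,No}.
\end{enumerate}

Let $\cH(u)$ be the set of $C^1_{\rm loc}(\overline{\R^N_+})$ limits of horizontal translates of $u$. By (P4), every sequence of such translates has a convergent subsequence. Every element of $\cH(u)$ solves \eqref{eq_P}.

\begin{lemma}\label{lem_narrow}
There is $\delta_0>0$ with the following property. If $\phi$ is bounded and continuous on a closed slab of width $\delta\le\delta_0$, satisfies \eqref{eq_super} inside and is nonnegative on the boundary, then $\phi\ge0$.
\end{lemma}

\begin{proof}
We may assume that the slab is $\Sigma_\delta$. Put $A:=2L/\lambda$ and choose $\delta_0\le\lambda/L$ with $A\delta_0^2<4$. Suppose that $\sigma:=\sup\phi^->0$. If
\[
\phi+\sigma Ax_N(\delta-x_N)+\varepsilon\sqrt{1+|x'|^2}
\]
is negative somewhere, it has a negative interior minimum. At that point $|\phi|\le\sigma$, and \eqref{eq_super} gives
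\[
0\ge2\lambda A\sigma-LA\delta\sigma-L\sigma-C\varepsilon\ge L\sigma-C\varepsilon .
\]
This is false for small $\varepsilon$. Letting $\varepsilon\to0$, we get $\sigma\le\sigma A\delta^2/4<\sigma$, a contradiction.
\end{proof}

When $F(0,0,0)=0$, translates of $u$ may tend to zero. The next lemma provides the correct local scale.

\begin{lemma}\label{lem_scale}
Let $0<a\le b$, and let $u$ be nondecreasing in $x_N$ on $\Sigma_a$. Assume that $F(0,0,0)=0$ or that $\inf u(\cdot,b)>0$. Then for every $h\ge b$ there is $C$ such that
\[
|\nabla u(x',t)|\le C\,u(x',b)\qquad\text{for all }x'\in\R^{N-1},\ 0\le t\le h .
\]
\end{lemma}

\begin{proof}
If $\inf u(\cdot,b)>0$, it suffices to note that $\nabla u$ is bounded. If $F(0,0,0)=0$, then $0$ is a solution, so $u\in\cS(\R^N_+)$. By (P2), $u(y',t)\le Cu(x',b)$ for $|y'-x'|\le2$ and $a\le t\le h+2$. Monotonicity extends this bound to $0\le t\le a$, and (P4) concludes.
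\end{proof}

\section{Moving planes}\label{sec_planes}

For $\mu>0$ put
\[
w_\mu(x):=u(x',2\mu-x_N)-u(x),\qquad x\in\overline{\Sigma_\mu}.
\]
By (F1) and (P1), $w_\mu\in\cS(\Sigma_\mu)$. Also $w_\mu\ge0$ on $\partial\Sigma_\mu$. Lemma \ref{lem_narrow} shows that
\begin{equation}\label{eq_T}
T:=\sup\{\mu>0:\ w_\nu\ge0\text{ in }\Sigma_\nu\text{ for all }0<\nu\le\mu\}
\end{equation}
satisfies $T\ge\delta_0$. The function $u$ is nondecreasing in $x_N$ on $\Sigma_T$. If $T<\infty$, then $w_T\ge0$ by continuity.

\begin{proposition}\label{prop_planes}
If $T<\infty$, then $F(0,0,0)<0$ and $\inf u(\cdot,2T)=0$.
\end{proposition}

\begin{proof}
Put $m(x'):=u(x',2T)$. If $\inf m=0$, some $v\in\cH(u)$ has an interior zero. Testing $v$ from below with the zero function gives $F(0,0,0)\le0$. So if the proposition fails, then $F(0,0,0)=0$ or $\inf m>0$. In both cases Lemma \ref{lem_scale} gives
\[
|\nabla u(x',t)|\le C_1m(x')\qquad\text{for }0\le t\le2T+1 .
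\]
Hence $w_T(x',t)\ge(1-2C_1t)\,m(x')\ge m(x')/2$ for $t\le\min\{T/2,1/(4C_1)\}$. Let $\delta:=\frac12\min\{\delta_0,T\}$. By (P2) there is $c>0$ such that
\[
w_T(x',t)\ge c\,m(x')\qquad\text{for }0\le t\le T-\delta .
\]
Let $\varepsilon:=\min\{\delta,\frac12,c/(2C_1)\}$ and $T\le\mu\le T+\varepsilon$. Then $w_\mu\ge w_T-2C_1\varepsilon m\ge0$ for $x_N\le T-\delta$. The remaining slab $\{T-\delta<x_N<\mu\}$ has width at most $\delta_0$, so $w_\mu\ge0$ there by Lemma \ref{lem_narrow}. This contradicts \eqref{eq_T}.
\end{proof}

\section{The slope estimate}\label{sec_slope}

By Proposition \ref{prop_planes}, $u$ is nondecreasing in $x_N$ under either hypothesis of Theorem \ref{thm_slope}. We assume this in the present section and the next.

A \emph{Killing field} is a vector field $\xi(x)=\xi_0+Bx$ with $B$ skew-symmetric.

\begin{lemma}\label{lem_killing}
For every Killing field $\xi$ one has $\xi\cdot\nabla u\in\cS(\R^N_+)$. In particular $u_N>0$ in $\R^N_+$.
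\end{lemma}

\begin{proof}
The flow $\Phi_\tau$ of $\xi$ consists of rigid motions. Fix a ball compactly contained in $\R^N_+$. For small $\tau$, the function $u\circ\Phi_\tau$ solves the equation in this ball by (F1). By (P1), $(u\circ\Phi_\tau-u)/\tau$ lies in $\cS$. Since $u\in C^1$, it converges uniformly to $\xi\cdot\nabla u$ as $\tau\to0$.

Taking $\xi=e_N$ and using (P3), we find that $u_N>0$ or $u_N\equiv0$. The latter would force $u\equiv0$.
\end{proof}

\begin{lemma}\label{lem_ratio}
For every $h>1$, the quotient $|\nabla u|/u_N$ is bounded on $\{1\le x_N\le h\}$.
\end{lemma}

\begin{proof}
Put $m(x'):=u(x',1)$. If $\inf m=0$, some $v\in\cH(u)$ vanishes at $(0,1)$. As $v$ is nondecreasing, $v_N(0,\frac12)=0$. Lemma \ref{lem_killing} applied to $v$ then forces $v\equiv0$, so $F(0,0,0)=0$. Thus Lemma \ref{lem_scale} applies with $a=b=1$ in every case. It gives $|\nabla u(x',t)|\le C_1m(x')$ for $0\le t\le h$, where we may take $C_1\ge1$.

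With $t_0:=1/(2C_1)$ we get $u(x',t_0)\le m(x')/2$. Hence $u_N(x',t)\ge m(x')/2$ for some $t\in[t_0,1]$. By (P2), $u_N(x',t)\ge c\,m(x')$ for all $t\in[1,h]$, with $c>0$ independent of $x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_slope}]
Fix a unit vector $e\perp e_N$ and write $u_e:=e\cdot\nabla u$. Let $C_0$ be a bound for $|\nabla u|/u_N$ on $\{1\le x_N\le2\}$. For $h\ge4$ put
\[
A:=\sup_{1\le x_N<h}\,(h-x_N)^2\,\frac{u_e}{u_N},
\]
which is finite by Lemma \ref{lem_ratio}. We claim that
\begin{equation}\label{eq_A}
A\le\max\{C_0h^2,\ 12\,C_H^2h^3\}.
\end{equation}
Assume that $A>C_0h^2$.

\emph{Step 1: a near maximum.} Along a maximizing sequence for $A$, the height is eventually larger than $2$. By Lemma \ref{lem_ratio} it stays at a positive distance from $h$. We can therefore choose $y$ with $2<y_N<h$ such that, with
\[
d:=h-y_N,\qquad r:=\min\{1,d/4\},
\]
we have
\begin{equation}\label{eq_near}
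Au_N(y)-d^2u_e(y)\le dr\,u_N(y).
\end{equation}
The ball $B_r(y)$ is contained in $\{1<x_N<h\}$.

\emph{Step 2: the Killing field.} Put $\tau:=x_N-y_N$ and
\[
\xi(x):=\big(A+2dr-2d\,e\cdot(x-y)\big)e_N-\big(d^2-2d\tau\big)e .
\]
The linear part of $\xi$ is $2d(e\otimes e_N-e_N\otimes e)$, which is skew-symmetric. So $\phi:=\xi\cdot\nabla u$ lies in $\cS$ by Lemma \ref{lem_killing}. In $B_r(y)$ we have
\[
0<d^2-2d\tau=(d-\tau)^2-\tau^2,\qquad u_e\le\frac{A\,u_N}{(d-\tau)^2},\qquad e\cdot(x-y)\le r .
\]
Consequently
\begin{equation}\label{eq_lower}
\phi\ \ge\ Au_N-(d^2-2d\tau)u_e\ \ge\ \frac{A\tau^2}{(d-\tau)^2}\,u_N\ \ge\ 0\qquad\text{in }B_r(y).
\end{equation}
At the center, \eqref{eq_near} gives $\phi(y)\le3dr\,u_N(y)$.

\emph{Step 3: the Harnack inequality.} Let $z:=y+\frac r2e_N$. We use \eqref{eq_lower} at $z$, and then (P2) for $\phi$ and for $u_N$:
\[
\frac{Ar^2}{4d^2}\,u_N(z)\le\phi(z)\le C_H\phi(y)\le3C_H\,dr\,u_N(y)\le3C_H^2\,dr\,u_N(z).
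\]
Thus $A\le12C_H^2d^3/r$. Since $d^3/r=\max\{d^3,4d^2\}\le h^3$, this proves \eqref{eq_A}.

\emph{Step 4: conclusion.} Given $x$ with $x_N\ge1$, take $h=4x_N$ in \eqref{eq_A}. This gives $u_e(x)\le Cx_Nu_N(x)$ with $C$ independent of $x$ and $e$, which is \eqref{eq_slope}.

By \eqref{eq_slope}, $u$ is nondecreasing along each curve $\sigma\mapsto(x'+\sigma e,\,t\exp(C\sigma))$ with $\sigma\ge0$ and $t\ge1$. Hence
\[
u\big(y',\,t\exp(C|x'-y'|)\big)\ge u(x',t)\qquad\text{for all }x',y'\in\R^{N-1},\ t\ge1 .
\]
Choosing $u(x',t)$ close to $M$, we see that $u(y',x_N)\to M$ as $x_N\to\infty$, locally uniformly in $y'$. So the constant $M$ is a locally uniform limit of solutions, and $F(0,0,M)=0$.
\end{proof}

\section{One-dimensional symmetry}\label{sec_sym}

We now assume (F3) as well. By (F2), for $s\in\R$ and $P\ge0$ there is a unique number $g(s,P)$ such that
\begin{equation}\label{eq_g}
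F\big(-g(s,P)\,e_N\otimes e_N,\ Pe_N,\ s\big)=0 .
\end{equation}
By (F1), a function $W(x_N)$ solves the equation exactly when $W''+g(W,|W'|)=0$. By (F2)--(F3), the function
\[
H(s,E):=g\big(s,\sqrt{2E^+}\big)
\]
is Lipschitz, say with constant $K_0$. Theorem \ref{thm_slope} gives $H(M,0)=0$. Let $E\in C^{1,1}([0,M])$ solve
\begin{equation}\label{eq_E}
E'(s)=-H(s,E(s)),\qquad E(M)=0 .
\end{equation}

\begin{lemma}\label{lem_upper}
One has $E>0$ on $(0,M)$, and either $E(0)>0$ or $E(0)=0<E'(0)$. The formula
\begin{equation}\label{eq_W}
\int_0^{W(t)}\frac{ds}{\sqrt{2E(s)}}=t
\end{equation}
defines a solution $W(x_N)$ of \eqref{eq_P}, and $u\le W(x_N)$.
\end{lemma}

\begin{proof}
Let $\overline w(t):=\sup_{x'}u(x',t)$. This function is Lipschitz and nondecreasing, with $\overline w(0)=0$ and $\overline w(\infty)=M$. As a supremum of solutions, it is a viscosity subsolution:
\[
\overline w''+g(\overline w,\overline w')\ge0 .
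\]
In particular it is semiconvex. Its right derivative $P\ge0$ is therefore the sum of a nondecreasing function and a linear one, and $P'\ge-H(\overline w,P^2/2)$ almost everywhere. Put $Q:=P^2/2-E(\overline w)$. Then
\[
Q'=P\big(P'+H(\overline w,E(\overline w))\big)\ge-K_0P|Q|\qquad\text{a.e.}
\]
The function $Q^+\exp(K_0\overline w)$ becomes nondecreasing after adding a linear function, and its derivative is nonnegative almost everywhere. Hence it is nondecreasing. Its lower limit at infinity is $0$, because $\liminf P=0$ and $E(M)=0$. So $Q\le0$, that is,
\begin{equation}\label{eq_first}
P^2\le2E(\overline w)\qquad\text{on }(0,\infty).
\end{equation}
In particular $E\ge0$ on $[0,M]$.

Suppose that $E(a)=E'(a)=0$ for some $a\in[0,M]$. Then $E(s)\le C(s-a)^2$, so $P\le C|\overline w-a|$. Since $\overline w$ is not constant, it never takes the value $a$. But $\overline w$ takes every value in $[0,M)$. This proves the assertions on $E$. Applied with $a=M$, it also shows that $\overline w<M$.

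The integral in \eqref{eq_W} now converges at $0$ and diverges at $M$. So $W$ is defined on $[0,\infty)$ and $W''=E'(W)=-g(W,W')$. Integrating \eqref{eq_first} gives $\overline w\le W$.
\end{proof}

\begin{lemma}\label{lem_lower}
If $E(0)>0$, then $u\ge W(x_N)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a strict subsolution in one variable.} For small $\delta>0$ let $E_\delta$ solve
\[
E_\delta'=-H(s,E_\delta)+2\delta,\qquad E_\delta(M)=0 .
\]
Then $E_\delta\to E$ uniformly as $\delta\to0$, and $E_\delta<0$ just to the left of $M$. Hence $E_\delta$ has a first zero $m=m_\delta\in(0,M)$, and $m_\delta\to M$. From $E_\delta'(m)\le0$ we get $g(m,0)\ge2\delta$.

Let $\widetilde E$ solve $\widetilde E'=-H(s,\widetilde E)+\delta$ with $\widetilde E(m)=0$. By comparison, $\widetilde E\ge E_\delta>0$ on $[0,m)$. Also $\widetilde E'(m)\le-\delta$. So the solution of
\[
V'=\sqrt{2\widetilde E(V)},\qquad V(0)=0,
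\]
reaches $m$ at a finite time $t_m$, with $V'(t_m)=0$. It satisfies $V''+g(V,V')=\delta$ on $[0,t_m]$. We extend $V$ by $m$ for $t\ge t_m$.

\emph{Step 2: radial subsolutions.} For $R>t_m$ and $y\in\R^N$ put
\[
\psi_y(x):=V(R-|x-y|),\qquad x\in\overline{B_R(y)}.
\]
In the annulus $R-t_m<|x-y|<R$, conditions (F1)--(F2) and \eqref{eq_g} give
\[
F(D^2\psi_y,\nabla\psi_y,\psi_y)\ge\lambda\delta-\frac{\Lambda(N-1)\max V'}{R-t_m},
\]
which is nonnegative for all large $R$. At a point of the closed inner ball, a test function touching $\psi_y$ from above has zero gradient and nonnegative Hessian, and $F(0,0,m)>0$. Thus $\psi_y$ is a viscosity subsolution in $B_R(y)$.

\emph{Step 3: sliding.} Consider the set of centers $y$ with $y_N>R$ such that $u>\psi_y$ on $\overline{B_R(y)}$. It is open. It is nonempty, because $m<M$ and $u\to M$ locally uniformly. It is relatively closed by (P1) and (P3), because $u>0=\psi_y$ on $\partial B_R(y)$. So it is all of $\{y_N>R\}$. Letting $y_N\downarrow R$ gives $u(x',t)\ge V(t)$ for all $x'$ and $0\le t\le R$. Since $R$ is arbitrarily large, this holds for every $t\ge0$.

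It follows that $u(x',t)\ge s$ whenever $s<m_\delta$ and $t\ge\int_0^s(2E_\delta)^{-1/2}$. Letting $\delta\to0$ yields $u\ge W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sym}]
If $E(0)>0$, Lemmas \ref{lem_upper} and \ref{lem_lower} give $u=W$. If $E(0)=0$, then $W'(0)=0$. The nonnegative function $W-u\in\cS(\R^N_+)$ vanishes on the boundary, and its inner normal derivative there is $-u_N\le0$. By (P3), $u=W$ again. Finally, $W$ depends only on $F$ and $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_pucci}]
Here $g(s,P)=g_\pm(s)$, so $E(s)=\int_s^Mg_\pm$. Since $E'(0)=-g_\pm(0)\le0$, the alternative $E(0)=0<E'(0)$ is excluded. Necessity and uniqueness follow from Theorems \ref{thm_slope} and \ref{thm_sym} and Lemma \ref{lem_upper}. Conversely, under the stated conditions \eqref{eq_W} defines a solution with supremum $M$.
\end{proof}

\section{Smooth operators without a sign condition}\label{sec_smooth}

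Let $F$ and $u$ be as in Theorem \ref{thm_smooth}. Schauder estimates for the tangential difference quotients, together with the equation, bound $u$ in $C^{3,\alpha}(\overline{\R^N_+})$. So the limits defining $\cH(u)$ hold in $C^3_{\rm loc}$.

We first reduce to (F1)--(F3). Choose $K$ larger than the suprema of $u$, $|\nabla u|$ and $|D^2u|$. On the convex set $\mathcal K:=\{|X|,|p|,|s|\le K\}$ we have $\lambda I\le F_X\le\Lambda I$ for suitable $\lambda,\Lambda>0$. Let $\Pi$ denote the nearest point projection onto the ball of radius $K$, and put
\[
\widetilde F(X,p,s):=\min_{|Y|\le K}\big\{F(Y,\Pi p,\Pi s)+\cM^+(X-Y)\big\}.
\]
Then $\widetilde F=F$ on $\mathcal K$, and $\widetilde F$ satisfies (F1) and (F2). It satisfies (F3) because $F\in C^2$ and $F_p(Y,0,s)=0$. We replace $F$ by $\widetilde F$.

If $T=\infty$ in \eqref{eq_T}, Theorems \ref{thm_slope} and \ref{thm_sym} give the first alternative of Theorem \ref{thm_smooth}. From now on we assume $T<\infty$, so that $F(0,0,0)<0$ by Proposition \ref{prop_planes}. Let $U$ solve
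\[
U''+g(U,|U'|)=0,\qquad U(0)=U'(0)=0 .
\]
We shall prove that $u=U(x_N)$. The plan, which is to compare the growth of $w_T$ with that of $u-U$, is that of \cite[Section 3]{QWW}.

We need uniqueness for the Cauchy problem \cite[Theorem 17.2.6]{Ho}, in the following form.

\begin{enumerate}[label=(P\arabic*),start=5]
\item Consider a linear uniformly elliptic equation in a slab, with Lipschitz leading coefficients and bounded lower order coefficients. A $C^2$ solution with zero Cauchy data on one face vanishes identically.
\end{enumerate}

\subsection{The periodic profile}

\begin{lemma}\label{lem_profile}
Let $v\in\cH(u)$ and $w^v(x):=v(x',2T-x_N)-v(x)$. If $w^v$ vanishes at some point with $0\le x_N<T$, then $v=U(x_N)$. Moreover $U\in\cH(u)$, and $U$ is symmetric about $T$ and $2T$-periodic.
\end{lemma}

\begin{proof}
We have $w^v\ge0$ and $v_N\ge0$ on $\overline{\Sigma_T}$. If $w^v(x',0)=0$, then $v$ has an interior minimum at $(x',2T)$, so $\partial_Nw^v(x',0)=-v_N(x',0)\le0$. Thus, wherever the zero lies, (P3) gives $w^v\equiv0$. Hence $v=0$ on $\{x_N=2T\}$. Since $v\ge0$, also $\nabla v=0$ there, and by symmetry $\nabla v=0$ on $\{x_N=0\}$. The equation then gives $D^2v=U''(0)\,e_N\otimes e_N$ on $\{x_N=0\}$.

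Suppose that $v$ and $U$ agree to second order on $\{0\le x_N\le t\}$ for some $t\ge0$. Slightly above the height $t$, the $2$-jet of $U$ lies in the interior of $\mathcal K$, and $U$ is of class $C^3$. There $v-U$ solves a linear equation with Lipschitz coefficients, so it vanishes by (P5). By continuation, $v=U$.

By Proposition \ref{prop_planes}, some $v\in\cH(u)$ vanishes at $(0,2T)$. This gives $U\in\cH(u)$ and the symmetry of $U$. Periodicity follows from $U(2T)=U'(2T)=0$.
\end{proof}

Suppose, for contradiction, that $u\ne U$. By Lemma \ref{lem_profile}, $w_T>0$ in $\Sigma_T$. Following \cite{QWW}, set
\[
D(x'):=w_T(x',T/2),\qquad S(x'):=\max_{0\le t\le3T/2}|u(x',t)-U(t)| .
\]
Lemma \ref{lem_profile} shows that
\begin{equation}\label{eq_DS}
0<D\le2S,\qquad\inf D=0,\qquad
D(x_j')\to0\ \Longrightarrow\ u(x_j'+\cdot,\cdot)\to U\ \text{ in }C^2_{\rm loc}.
\end{equation}

The $2$-jet of $U(x_N)$ is fixed by $O(N-1)$. By (F1), the linearization of $F$ at $U$ therefore has the form
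\[
\cL=\gamma(t)\Delta_{x'}+\cL_0,\qquad \cL_0=a(t)\partial_{tt}+b(t)\partial_t+c(t),\qquad t=x_N,
\]
with $C^1$ coefficients and $a,\gamma>0$. The function $Z:=U'$ solves $\cL_0Z=0$. It is nonnegative on $[0,T]$ and vanishes at both ends, and $Z'(0)=-g(0,0)>0$. Since its zeros are simple,
\begin{equation}\label{eq_Z}
Z>0\ \text{ on }(0,T),\qquad Z'(0)>0>Z'(T).
\end{equation}

The difference of two solutions solves a linear equation, whose coefficients are averages of derivatives of $F$. These coefficients are uniformly Lipschitz. They converge locally uniformly to those of $\cL$ when both solutions tend to $U$ in $C^2_{\rm loc}$. By Schauder estimates, locally bounded multiples of such differences converge in $C^2_{\rm loc}$, along a subsequence, to solutions of $\cL\phi=0$.

\subsection{Slow growth of the reflection error}

To control positive solutions of $\cL\omega=0$, we project onto a principal eigenfunction of the cross-section and compare the projection with point values by the Harnack inequality. This device is used for a Schr\"odinger equation by Sourdis \cite{So} (the projection) and Le \cite{Le} (the comparison).

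\begin{lemma}\label{lem_slow}
For every $\varepsilon>0$ there are $\ell,\tau>0$ such that
\[
D(x')<\tau\quad\Longrightarrow\quad D(y')\le\exp(\varepsilon\ell)\,D(x')\quad\text{for }|y'-x'|\le\ell .
\]
\end{lemma}

\begin{proof}
We first show that every positive solution of $\cL\omega=0$ in $\Sigma_T$ satisfies
\begin{equation}\label{eq_subexp}
\omega(y',T/2)\le C_\varepsilon\exp\big(\tfrac\varepsilon2|y'-x'|\big)\,\omega(x',T/2),
\end{equation}
with $C_\varepsilon$ independent of $\omega$. Let $\psi>0$ be the principal Dirichlet eigenfunction of
\[
\cL_0\psi=-\kappa^2\gamma\psi\qquad\text{on }I=(\delta,T-\delta).
\]
By \eqref{eq_Z}, the principal eigenvalue on $(0,T)$ is zero. So $\kappa>0$, and we can fix $\delta$ so small that $4\kappa\le\varepsilon$. Put
\[
k(t):=\exp\int_0^t\frac ba,\qquad \overline\omega(x'):=\int_I\omega(x',t)\,\frac{k\gamma}{a}\,\psi\,dt .
\]
Since $\frac ka\cL_0\omega=(k\omega_t)_t+\frac{kc}a\omega$, two integrations by parts give
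\[
-\Delta\overline\omega+\kappa^2\overline\omega=-\big[k\,\omega\,\psi'\big]_{t=\delta}^{t=T-\delta}\ge0 .
\]
The function $\exp(-2\kappa|x'-y'|)$ is a subsolution of $-\Delta+\kappa^2$ for $|x'-y'|\ge N/\kappa$. By the Harnack inequality, $\overline\omega$ is comparable to $\omega(y',T/2)$ on the ball $|x'-y'|\le N/\kappa$, for every $y'$. The maximum principle outside this ball gives
\[
\overline\omega(x')\ge C^{-1}\omega(y',T/2)\exp(-2\kappa|x'-y'|),
\]
and \eqref{eq_subexp} follows.

Choose $\ell$ with $C_\varepsilon<\exp(\varepsilon\ell/2)$. If no $\tau$ works, the conclusion fails at points $x_j'$ with $D(x_j')\to0$. The functions $w_T(x_j'+\cdot,\cdot)/D(x_j')$ are locally bounded in $\Sigma_T$ by (P2). By \eqref{eq_DS}, a subsequence converges to a positive solution of $\cL\omega=0$ with
\[
\omega(0,T/2)=1,\qquad\max_{|y'|\le\ell}\omega(y',T/2)\ge\exp(\varepsilon\ell).
\]
This contradicts \eqref{eq_subexp}.
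\end{proof}

\subsection{Fast growth of the distance to the profile}

The Fourier argument in Step 2 below is that of \cite[Lemma 3.4]{QWW}.

\begin{lemma}\label{lem_fast}
There are $r,\eta>0$ with the following property. If $S(x')<\eta$, then $S(y')\ge2S(x')$ for some $y'$ with $|y'-x'|\le r$.
\end{lemma}

\begin{proof}
Otherwise there are points $x_j'$ with $S(x_j')\to0$ and $S\le2S(x_j')$ on $\{|y'-x_j'|\le j\}$. Put
\[
\phi_j(x',t):=\frac{u(x_j'+x',t)-U(t)}{S(x_j')}.
\]

\emph{Step 1: the limit.} We have $|\phi_j|\le2$ for $|x'|\le j$ and $t\le3T/2$. For $3T/2\le t\le7T/4$, the symmetry of $U$ gives
\[
\phi_j(x',t)=\phi_j(x',2T-t)+\frac{w_T(x_j'+x',2T-t)}{S(x_j')}.
\]
For $|x'|\le j$ the last term is bounded, by (P2) and $D\le2S$. So a subsequence converges in $C^2_{\rm loc}(\{0\le t<7T/4\})$ to a bounded solution of $\cL\phi=0$. The limit is not zero, since $\max_{t\le3T/2}|\phi(0,t)|=1$. Its first and second derivatives are bounded on $\overline{\Sigma_T}$. Since $u_N\ge0$ on $\overline{\Sigma_T}$ and $U'(0)=U'(T)=0$,
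\[
\phi(\cdot,0)=0,\qquad\phi_t(\cdot,0)\ge0,\qquad\phi_t(\cdot,T)\ge0 .
\]

\emph{Step 2: the limit vanishes.} Let $\rho\ge0$ be a Schwartz function on $\R^{N-1}$ with $\rho(0)>0$ and $\widehat\rho$ supported in the unit ball. Let $\Phi$ be the convolution of $\phi$ in $x'$ with $\rho(\cdot/R)$, and put $\sigma:=\sup_{\Sigma_T}|\Phi|$. By Bernstein's inequality,
\[
|\cL_0\Phi|=\gamma|\Delta_{x'}\Phi|\le CR^{-2}\sigma\qquad\text{in }\Sigma_T .
\]
Fix $x'$ and put $\theta:=\Phi_t(x',0)/Z'(0)\ge0$. The function $\Phi(x',\cdot)-\theta Z$ has zero Cauchy data at $t=0$, so
\[
\|\Phi(x',\cdot)-\theta Z\|_{C^1([0,T])}\le CR^{-2}\sigma .
\]
Since $\Phi_t(x',T)\ge0>Z'(T)$, this forces $\theta\le CR^{-2}\sigma$. Hence $\sigma\le CR^{-2}\sigma$, with $C$ independent of $R$. For large $R$ we get $\Phi=0$ in $\Sigma_T$, so $\Phi_t(\cdot,0)=0$. As $\phi_t(\cdot,0)$ and $\rho$ are nonnegative and $\rho(0)>0$, it follows that $\phi_t(\cdot,0)=0$. Now (P5) gives $\phi\equiv0$, a contradiction.
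\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_smooth}]
Let $r,\eta$ be given by Lemma \ref{lem_fast}. Take $\ell,\tau$ from Lemma \ref{lem_slow} with $\varepsilon:=(\log2)/(2r)$. By \eqref{eq_DS}, after decreasing $\tau$ we may assume that $D<\tau$ implies $S<\eta$.

Choose $x'$ with $d:=D(x')<\tau$, so that $S(x')\ge d/2$. Iterating Lemma \ref{lem_fast}, we reach a point $y'$ with $S(y')\ge\eta$ after $n$ steps, where $2^n\le4\eta/d$. Thus $D(y')\ge\tau$ and $|y'-x'|\le nr$. Now follow the segment from $x'$ to $y'$ in steps of length $\ell$, the last one possibly shorter, until $D$ first reaches $\tau$. Lemma \ref{lem_slow} gives
\[
\tau\le d\exp\big(\varepsilon(nr+\ell)\big)=d\,2^{n/2}\exp(\varepsilon\ell)\le2\exp(\varepsilon\ell)\sqrt{\eta d}.
\]
This is impossible for small $d$, and $\inf D=0$. Therefore $u=U$. This solution is periodic and vanishes on $\{x_N=2T\}$, so it is not positive.
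\end{proof}

\section{A counterexample with a linear gradient term}\label{sec_counter}

\begin{proof}[Proof of Theorem \ref{thm_counter}]
It suffices to treat $N=2$. The substitution $u=1-\exp(-z)$ turns \eqref{eq_counter} into
\begin{equation}\label{eq_z}
\Delta z+k(|\nabla z|)=0,\qquad k(r):=(r-1)(2-r).
\end{equation}
Both $x_2$ and $2x_2$ are solutions, and we construct a solution connecting them. Let $e:=(\sqrt7/4,\,3/4)$ and
\[
\zeta:=8\log\Big(\exp\frac{x_2}8+\exp\frac{e\cdot x}8\Big),\qquad
\eta:=-8\log\Big(\exp\frac{-x_2}4+\exp\frac{-e\cdot x}8\Big).
\]

\emph{Step 1: barriers.} At each point, $\nabla\zeta=\vartheta e_2+(1-\vartheta)e$ for some $\vartheta\in(0,1)$. With $r=|\nabla\zeta|<1$,
\[
\Delta\zeta=\tfrac18\vartheta(1-\vartheta)|e-e_2|^2=\tfrac18(1-r^2)\le1-r\le-k(r).
\]
So $\zeta$ is a supersolution. Similarly $\nabla\eta=2\vartheta e_2+(1-\vartheta)e$ for some $\vartheta\in(0,1)$. Since $|2e_2-e|^2=2$,
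\[
\Delta\eta=-\tfrac14\vartheta(1-\vartheta),\qquad r^2:=|\nabla\eta|^2=1+\vartheta+2\vartheta^2 .
\]
Then $r^2-1\ge\vartheta$ and $4-r^2\ge3(1-\vartheta)$, so
\[
k(r)=\frac{(r^2-1)(4-r^2)}{(r+1)(r+2)}\ge\tfrac14\vartheta(1-\vartheta).
\]
So $\eta$ is a subsolution. Hence
\[
\underline z:=\max\{x_2,\eta\},\qquad\overline z:=\min\{2x_2,\zeta\}
\]
are a weak subsolution and a weak supersolution of \eqref{eq_z}. Since $\eta\le\min\{2x_2,e\cdot x\}$ and $\zeta\ge\max\{x_2,e\cdot x\}$, we have $\underline z\le\overline z$ in $\R^2_+$. Both functions vanish on the boundary and are nondecreasing in $x_2$.

\emph{Step 2: a monotone solution.} Equation \eqref{eq_counter} has linear growth in the gradient, so the method of sub- and supersolutions \cite{DH} applies to it on $Q_R:=(-R,R)\times(0,R)$. It gives a solution $z_R\in C^2(Q_R)\cap C(\overline{Q_R})$ of \eqref{eq_z} with
\[
\underline z\le z_R\le\overline z\ \text{ in }Q_R,\qquad z_R=\overline z\ \text{ on }\partial Q_R .
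\]
For $0<h<R$, the function $z_R(x+he_2)-z_R(x)$ is nonnegative on the boundary of $(-R,R)\times(0,R-h)$. It solves a linear elliptic equation with no zeroth order term, so it is nonnegative inside. By interior estimates, a subsequence of $z_R$ converges as $R\to\infty$ to a classical solution $z$ in $\R^2_+$. It is nondecreasing in $x_2$ and satisfies $\underline z\le z\le\overline z$.

Thus $u=1-\exp(-z)$ solves \eqref{eq_P} with $0<u<1$, and $u_N>0$ by Theorem \ref{thm_slope}. Finally, $\eta\to2x_2$ as $x_1\to+\infty$, and $\zeta\to x_2$ as $x_1\to-\infty$. Therefore
\[
\lim_{x_1\to+\infty}u(x_1,x_2)=1-\exp(-2x_2),\qquad\lim_{x_1\to-\infty}u(x_1,x_2)=1-\exp(-x_2),
\]
and $u$ is not a function of $x_2$ alone.
\end{proof}

\end{document}
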